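\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\proof}{\noindent{\bf Proof:}\ \ }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cV}{{\cal V}}
\newcommand{\sX}{{\sf X}}
\newcommand{\sZ}{{\sf Z}}
\newcommand{\sF}{{\sf F}}
\newcommand{\sS}{{\sf S}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\eps}{\epsilon}
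\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}
\title{Higher Moments of Translation Invariant\\ Random Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a ring of $2t$ spins of dimension $q\geq2$ driven by a brickwork circuit with purely temporal disorder: each layer consists of a single random two-site gate, repeated around the ring. We prove that the moment operators of this circuit have a spectral gap independent of $t$ and of the order $n$ of the moment, for all $n$ up to an exponential in $t$. The circuit is therefore an approximate $n$-design for the group of translation invariant unitaries at depth $O(nt)$. We also determine the closed group generated by the layers, for all $(q,t)\neq(2,2)$.

By exchanging space and time, we obtain the higher moments of the spectral form factor of disordered dual-unitary Floquet circuits, a question left open by Bertini, Kos and Prosen. For arbitrary interacting dual-unitary gates on $2L$ sites and arbitrarily weak on-site disorder, the traces of the powers $1\ll t\ll L$ of the Floquet operator are asymptotically independent complex Gaussians of variance $t$. For fixed $t$ we compute the limit law. Its moments take the random matrix value $n!\,t^n$ up to $n\simeq q^{2t}/t$, except when $q=t=2$.
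\end{abstract}

\section{Introduction}

Brickwork circuits are discrete time models of local many-body dynamics. Spins are placed on a ring, and two-site unitary matrices, called {\it gates}, act alternately on the even and on the odd bonds. A basic question is to what extent such an evolution resembles a Haar distributed unitary matrix. In quantum information theory one compares moments, and a random unitary whose moments of order $n$ are close to those of the Haar measure is called an {\it approximate $n$-design}. In quantum chaos one repeats a fixed disordered period $\U$ and compares the statistics of the traces $\tr \U^t$ with those of the circular ensembles. For the circular unitary ensemble of large dimension, these traces behave as independent complex Gaussians of variance $t$, see \cite{DS}.

\medskip

This paper deals with circuits in which the same gate is used on all the bonds of a layer, different layers being independent. They are many-body counterparts of the quantum walks with temporal disorder of Joye \cite{J}, whose scheme we borrow. In that work, the tensor product of one step with its complex conjugate is averaged over the disorder. This reduces the problem to the powers of a single contraction with an explicit invariant vector, and the long time behavior follows from the assumption that the rest of the spectrum lies inside the unit disc. We apply this reduction to higher tensor powers. The invariant vectors are then {\it pairings}, which permute the copies of the ring and translate each of them. Our main task is to prove the spectral assumption, with a gap that depends neither on the size of the ring nor on the number of copies.

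Here is an informal account of the results. Section \ref{setup} is deterministic. It shows that a vector which is almost fixed by all the layers is close to a combination of pairings. In Section \ref{rand} we deduce Theorem \ref{gap}: if $U_L$ is made of $2L$ random layers on $2t$ spins of dimension $q$, then
$$
\big\|\E\big(U_L^{\otimes n}\otimes\overline{U_L}^{\,\otimes n}\big)-\Pi\big\|\leq Ce^{-\gamma L}
\qquad\mbox{for all } n\leq 10^{-3}q^{t/30}.
$$
Here $\Pi$ is the corresponding Haar average over all translation invariant unitaries, and $C,\gamma>0$ do not depend on $t,n,L$. Hence $U_L$ is an approximate $n$-design for $L=O(nt)$, and its complexity grows at least linearly in $L$ for an exponentially long time.

Section \ref{fixed} treats all orders $n$ on a ring of fixed size. Theorem \ref{group} says that the layers generate a dense subgroup of the product of the special unitary groups of the momentum sectors, unless $q=t=2$. We show that this case is a true exception.

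In Section \ref{dual} we turn to dual-unitary Floquet circuits $\U_L$ on $2L$ sites with static on-site disorder. Read in the space direction, they become translation invariant circuits with temporal disorder. Theorem \ref{sff} states that
$$
\big(t_i^{-1/2}\,\tr\U_L^{t_i}\big)_{i=1,\dots,r}\ \longrightarrow\ \mbox{i.i.d. standard complex Gaussians}
$$
for distinct times $1\ll t_i\ll L$. It also states that for fixed $t$, with $(q,t)\ne(2,2)$,
\begin{equation}\label{conj}
\lim_{L\to\infty}\E\,|\tr\U_L^t|^{2n}=n!\,t^n\qquad\mbox{if } n<(q^{2t}-2q^t)/t .
\end{equation}
Some restriction on $n$ is necessary, because $|\tr \U_L^t|\leq q^{2t}$.

\bigskip

We now relate these statements to earlier work. The space direction transfer matrix was used by Bertini, Kos and Prosen to compute the spectral form factor of the self-dual kicked Ising chain \cite{BKP1}. In \cite{BKP2}, the closest work to ours, they proved (\ref{conj}) for $n=1$, for qubits and for a family of gates with $q>2$. They also discussed $n\geq2$, where the pairings give a lower bound, and left the matching upper bound open. For the kicked Ising chain, \cite{FBP} gives lower bounds on the higher moments and checks numerically that they are attained. See \cite{Be} for a recent review, and \cite{I} for a proof of the ramp in a static local Hamiltonian.

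Circuits whose gates are all independent form designs by \cite{BHH}. Gaps uniform in the order, up to exponentially large orders, are proved in \cite{CHHLMT}; see also \cite{BH} for constant gaps and \cite{Y} for circuits with a conserved charge. Translation invariant random circuits are studied at large $q$ and numerically in \cite{CSHD}, and the Lie algebras of translation invariant spin chains are considered in \cite{ZZKS}. We know of no earlier proof that translation invariant brickwork circuits with fixed $q$ form designs of order $n\geq2$ in polynomial depth. The difficulty is that a layer has a bounded number of random parameters, so that its moment operator is not a product of local projectors.

Several ingredients come from elsewhere. Lemma \ref{pp} adapts the argument for relative property (T) of Burger \cite{Bu}, Shalom \cite{Sh} and Kassabov \cite{K1}. The idea of using such rigidity to reach exponentially many independent operations from boundedly many generators is Kassabov's \cite{K2}; see also \cite{CK}. It was brought to random circuits in \cite{CHHLMT}. We treat phases as in the classical argument for central extensions, see \cite{BHV}. The restriction to collision free configurations follows \cite{MPSY} and \cite{CHHLMT}. Letting two registers control each other in turn goes back to \cite{LR}, and is used for designs in \cite{CSBH}.

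\section{General Setup}\label{setup}

Fix $q\geq2$ and $\omega=e^{2\pi i/q}$. In this section, $C$ denotes constants that depend on $q$ only.

Let $\Omega=\Z_q^{\Z}$, with the shift $(\sigma x)_j=x_{j+1}$, and let $X_t=\{x\in\Omega:\sigma^tx=x\}$. We identify $X_t$ with the set of words indexed by $\Z_t$. By period we always mean least period, and $x\in X_t$ is {\it primitive} if its period is $t$. At most $2q^r$ points of $\Omega$ have period $\leq r$.

The ring has $2t$ sites, which carry the letters $x_0,y_0,x_1,y_1,\dots,x_{t-1},y_{t-1}$ in this order. We name each site after its letter, and we call $x$ and $y$ the two {\it tracks}. The Hilbert space is $\cH_t=l^2(X_t)\otimes l^2(X_t)$, with basis $|x,y\ket$, and the translation is $T|x,y\ket=|\sigma x,\sigma y\ket$. For $A\in SU(q^2)$, the two {\it layers} with gate $A$ are
\begin{equation}
B_0(A)=\bigotimes_{\tau\in\Z_t}A_{x_\tau y_\tau},\qquad
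B_1(A)=\bigotimes_{\tau\in\Z_t}A_{y_\tau x_{\tau+1}} .
\end{equation}
They commute with $T$. These formulas make sense for all $t$ at once, so we regard the layers as elements of the compact group ${\cal U}=\prod_{t\geq1}U(\cH_t)$.

All representations below are unitary and finite dimensional. Given a continuous representation $\pi$ of ${\cal U}$ and a unit vector $\Psi$, we set
\begin{equation}
\delta(g)=\|\pi(g)\Psi-\Psi\|,\qquad
\eps(\Psi)=\max_{j=0,1}\ \sup_{A\in SU(q^2)}\delta(B_j(A))\ \leq 2 .
\end{equation}
Note that $\delta(gh)\leq\delta(g)+\delta(h)$ and $\delta(g^{-1})=\delta(g)$.

\subsection{Controlled gates}

A function on $\Omega$ is {\it local} if it depends on finitely many coordinates. For a local $u:\Omega\to U(q)$, define elements of ${\cal U}$ by
\begin{equation}
K(u)=\sum_{x\in X_t}|x\ket\bra x|\otimes\bigotimes_{\tau\in\Z_t}u(\sigma^\tau x)_{y_\tau},\qquad
K'(u)=\sum_{y\in X_t}\Big(\bigotimes_{\tau\in\Z_t}u(\sigma^\tau y)_{x_\tau}\Big)\otimes|y\ket\bra y| .
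\end{equation}
Both are multiplicative in $u$. Our first goal is to bound $\delta(K(u))$ in terms of $\eps(\Psi)$, however many coordinates $u$ depends on.

Let $\cA$ be the additive group of local functions $\Omega\to\Z_q$. Let $R_0,\dots,R_{2q}$ be the following endomorphisms of $\cA$: $R_0f=f\circ\sigma+f\circ\sigma^{-1}$, and the multiplications by the indicators $1_{\{x_0=a\}}$ and $1_{\{x_1=a\}}$, $a\in\Z_q$.

\begin{lem}\label{gen}
The functions $R_{i_1}\cdots R_{i_l}1$, $l\geq0$, generate $\cA$.
\end{lem}
\proof
Let $\cA_0$ be the subgroup they generate, and let $\cA_1$ be the group of functions all of whose translates lie in $\cA_0$. If $f$ and $f\circ\sigma$ belong to $\cA_0$, repeated use of $R_0$ gives $f\in\cA_1$. Now let $f\in\cA_1$ and $h=1_{\{x_0=a\}}f$. Both $h$ and $h\circ\sigma=1_{\{x_1=a\}}\,f\circ\sigma$ are in $\cA_0$, so $h\in\cA_1$. Since $\cA_1$ is shift invariant and contains $1$, it contains the indicators of all cylinders.
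\ep

Let $\hat\cA={\rm Hom}(\cA,\Z_q)$, and consider the bijections of $\hat\cA^2$ given by
\begin{equation}\label{theta}
\theta_i(\alpha,\beta)=(\alpha+\beta\circ R_i,\beta),\quad
\theta_S(\alpha,\beta)=(\alpha+\beta,\beta),\quad
\theta_F(\alpha,\beta)=(\beta,-\alpha).
\end{equation}

\begin{lem}\label{pp}
Let $m$ be a finitely supported probability measure on $\hat\cA^2$. Assume that $m(\{\beta(1)\neq0\})\leq\kappa$, and that $|m(\theta E)-m(E)|\leq\kappa$ for every set $E$ and every map $\theta$ in (\ref{theta}). Then $m(\{(0,0)\})\geq1-C\kappa$.
\end{lem}
\proof
Let $\nu(\alpha)$ be the least $l$ such that $\alpha(R_{i_1}\cdots R_{i_l}1)\neq0$ for some $i_1,\dots,i_l$. By Lemma \ref{gen}, $\nu(\alpha)=\infty$ only for $\alpha=0$. If $\nu(\alpha')<\nu(\alpha)$, then $\nu(\alpha+\alpha')=\nu(\alpha')$. If $1\leq\nu(\beta)<\infty$, we can choose an index $i(\beta)$ with $\nu(\beta\circ R_{i(\beta)})=\nu(\beta)-1$.

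Split $\hat\cA^2\setminus\{(0,0)\}$ into the sets $E_<$, $E_=$, $E_>$ on which $\nu(\alpha)$ is respectively smaller than, equal to, and larger than $\nu(\beta)$. Let $E_i$ be the part of $E_=\cup E_>$ where $\nu(\beta)\geq1$ and $i(\beta)=i$. Then $\theta_iE_i\subset E_<$. The sets $\theta_iE_i$ are pairwise disjoint, because $\theta_i$ does not change $\beta$. Therefore
\begin{equation}
m(E_=)+m(E_>)\leq\kappa+\sum_im(E_i)\leq m(E_<)+(2q+2)\kappa .
\end{equation}
Since $\theta_FE_>=E_<$, we also have $m(E_<)\leq m(E_>)+\kappa$. Hence $m(E_=)\leq C\kappa$. Finally, $\theta_SE_>\subset E_=$ gives $m(E_>)\leq C\kappa$, and then $m(E_<)\leq C\kappa$.
\ep

\begin{prop}\label{rigid}
For every finite set $\Sigma\subset SU(q)$ there is $C_\Sigma<\infty$ such that, for every $\pi$, every unit vector $\Psi$ and every local $u:\Omega\to\Sigma$,
\begin{equation}
\delta(K(u))+\delta(K'(u))\leq C_\Sigma\sqrt{\eps(\Psi)} .
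\end{equation}
\end{prop}
\proof
Write $\eps=\eps(\Psi)$. The rotation of the ring by one site exchanges $B_0$ and $B_1$, and turns $K(u)$ into $K'(u\circ\sigma^{-1})$. So it is enough to treat $K(u)$.

{\it Step 1: removing phases.} Let ${\cal D}\subset{\cal U}$ be the subgroup of elements that commute with all the projectors $|x\ket\bra x|\otimes\I$. Let ${\cal Z}\subset{\cal D}$ consist of the elements that are scalar on the range of each of these projectors. As ${\cal Z}$ is central in ${\cal D}$, we can decompose $\pi|_{\cal D}=\oplus_\chi\pi_\chi$ and $\Psi=\oplus_\chi\Psi_\chi$ according to the characters of ${\cal Z}$. Omitting the components with $\Psi_\chi=0$, put
$$
\hat\pi=\bigoplus_\chi\pi_\chi\otimes\overline{\pi_\chi},\qquad
\hat\Psi=\bigoplus_\chi\frac{\Psi_\chi\otimes\overline{\Psi_\chi}}{\|\Psi_\chi\|},\qquad
\hat\delta(g)=\|\hat\pi(g)\hat\Psi-\hat\Psi\| .
$$
Then $\|\hat\Psi\|=1$ and $\hat\pi$ is trivial on ${\cal Z}$. For unit vectors $a,b$ with $r=|\bra a|b\ket|$, one has $\|a\otimes\bar a-b\otimes\bar b\|^2=2-2r^2$ and $\min_{|z|=1}\|a-zb\|^2=2-2r$. Hence, for $g\in{\cal D}$,
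\begin{equation}\label{hat}
\sum_\chi\min_{|z|=1}\|z\,\pi_\chi(g)\Psi_\chi-\Psi_\chi\|^2\leq\hat\delta(g)^2\leq2\,\delta(g)^2 .
\end{equation}
A commutator is unchanged when its entries are multiplied by a phase in each component $\chi$. The first inequality in (\ref{hat}) thus gives
\begin{equation}\label{comm}
\delta(ghg^{-1}h^{-1})\leq2\hat\delta(g)+2\hat\delta(h),\qquad g,h\in{\cal D}.
\end{equation}

{\it Step 2: controlled Pauli gates.} Define on $\C^q$
$$
\sX|a\ket=|a+1\ket,\quad \sZ|a\ket=\omega^a|a\ket,\quad
\sS|a\ket=e^{i\pi a(a+q)/q}|a\ket,\quad
\sF|a\ket=q^{-1/2}\sum_b\omega^{ab}|b\ket .
$$
Then $\sF\sX\sF^*=\sZ$ and $\sF\sZ\sF^*=\sX^{-1}$, while $\sS\sX\sS^*$ is a multiple of $\sX\sZ$. Since $\hat\pi$ is trivial on ${\cal Z}$, the formula $\rho(f,g)=\hat\pi(K(\sX^f\sZ^g))$ defines a representation of the abelian group $\cA^2$. Let $m$ be the spectral measure of $\hat\Psi$ for $\rho$, where $(\alpha,\beta)\in\hat\cA^2$ stands for the character $\omega^{\alpha(f)+\beta(g)}$.

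Let $Q\in{\cal D}$ be the multiplication by $\omega^{\sum_\tau y_\tau y_{\tau+1}}$. Modulo ${\cal Z}$, conjugation acts on the elements $K(\sX^f\sZ^g)$ as follows:
\begin{equation}\label{table}
\begin{array}{ll}
Q:&(f,g)\mapsto(f,\,g+R_0f),\\
K(\sS^{1_{\{x_j=a\}}}),\ j=0,1:&(f,g)\mapsto(f,\,g+1_{\{x_j=a\}}f),\\
K(\sS):&(f,g)\mapsto(f,\,g+f),\\
K(\sF):&(f,g)\mapsto(-g,\,f).
\end{array}
\end{equation}
For the first line, expand $\sum_\tau(y_\tau+f_\tau)(y_{\tau+1}+f_{\tau+1})$ with $f_\tau=f(\sigma^\tau x)$. The dual maps of (\ref{table}) are those of (\ref{theta}).

If $u$ depends on $x_0$ only, or on $x_1$ only, then $K(u)$ is a layer up to an element of ${\cal Z}$. Moreover $\sZ^a\sX^b\sZ^{-a}\sX^{-b}=\omega^{ab}$. So $Q$ is the commutator of the two layers that apply $\sZ^{y_\tau}$, respectively $\sX^{y_{\tau+1}}$, to the site $x_{\tau+1}$; the phases that normalize their determinants cancel. By (\ref{hat}), $\hat\delta\leq6\eps$ for $K(\sZ)$ and for all the elements listed in (\ref{table}).

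It follows that $|m(\theta E)-m(E)|\leq12\eps$, and that
$$
|\omega-1|^2\,m(\{\beta(1)\neq0\})\leq\hat\delta(K(\sZ))^2\leq C\eps .
$$
Lemma \ref{pp} gives $m(\{(0,0)\})\geq1-C\eps$. Hence $\hat\delta(K(\sX^f))\leq C\sqrt\eps$ for all $f\in\cA$.

{\it Step 3: general gates.} Let $f$ be a local function with values in $\{0,1\}$. The commutator of $K(\sF)$ and $K(\sX^f)$ is $K(a_0^f)$, where $a_0=\sZ\sX^{-1}$ is a noncentral element of $SU(q)$. By (\ref{comm}), $\delta(K(a_0^f))\leq C\sqrt\eps$. A proper normal subgroup of $SU(q)$, closed or not, is central. So each $a\in\Sigma$ is a finite product of conjugates $b\,a_0^{\pm1}b^{-1}$ with $b\in SU(q)$. As $K(b)$ is a layer, we get $\delta(K(a^f))\leq C_a\sqrt\eps$, uniformly in $f$. We conclude by writing $K(u)=\prod_{a\in\Sigma}K(a^{1_{\{u=a\}}})$.
\ep

\subsection{Pairings}

Let $\bt=(t_1,\dots,t_n)$ and $\bt'=(t'_1,\dots,t'_{n'})$ be lists of positive integers, one of which may be empty. Put $|\bt|=\sum_it_i$ and $\cH_\bt=\otimes_i\cH_{t_i}$. For $g=(g_t)_{t\geq1}\in{\cal U}$, put $g_\bt=\otimes_ig_{t_i}$. We consider the representation
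\begin{equation}\label{pi}
\pi_{\bt,\bt'}(g)\Psi=g_\bt\,\Psi\,g_{\bt'}^*,\qquad\Psi:\cH_{\bt'}\to\cH_\bt ,
\end{equation}
where the vectors $\Psi$ carry the Hilbert-Schmidt norm. It is equivalent to $g_\bt\otimes\overline{g_{\bt'}}$.

A {\it pairing} $w$ is a size preserving bijection from the rings of $\bt'$ to those of $\bt$, together with a translation of each ring. It acts on the configurations of one track, and it defines the unitary map $w|\bx',\by'\ket=|w\bx',w\by'\ket$. As a vector in (\ref{pi}), $w$ is fixed by every $g$ that commutes with $T$. If $\bt'$ is a rearrangement of $\bt$ in which each integer $s$ occurs $m_s$ times, there are $\prod_sm_s!\,s^{m_s}$ pairings. Otherwise there are none.

\medskip

{\bf Assumption N:} With $t_*$ the smallest entry of $\bt$ and $\bt'$,
\begin{equation}
\max(n,n')\leq10^{-3}q^{t_*/30}.
\end{equation}

We call $\bx=(x^1,\dots,x^n)\in\prod_iX_{t_i}$ {\it generic} if the $|\bt|$ points $\sigma^\tau x^i\in\Omega$, $\tau\in\Z_{t_i}$, are all distinct. Let $\Lambda_x$ and $\Lambda_y$ be the projectors in $\cH_\bt$ onto the configurations whose first, respectively second, track is generic. Let $\Lambda=\Lambda_x\Lambda_y$, and define $\Lambda'$ in $\cH_{\bt'}$ in the same way.

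We shall use two auxiliary random functions. By Carath\'eodory's theorem, there is a finitely supported probability $\lambda$ on $SU(q)$ which agrees with the Haar measure on polynomials of degree at most four in the entries and their conjugates. The union of the sets $X_s$, over the entries $s$ of $\bt$ and $\bt'$, is finite. Any function on it extends to a local function with the same range. We can therefore choose random local functions $u$ and $\zeta$ whose values on this union are all independent, those of $u$ with law $\lambda$ and those of $\zeta$ uniform on $\{\omega^j\I\}\subset SU(q)$. Proposition \ref{rigid} applies to every realization, with a constant that depends on $q$ only.

\begin{lem}\label{escape}
Under Assumption N, every unit vector $\Psi$ satisfies
\begin{equation}
\|\Psi-\Lambda\Psi\Lambda'\|\leq\frac15+C\sqrt{\eps(\Psi)} .
\end{equation}
\end{lem}
\proof
Let $F$ be the layer that applies $\sF$, normalized to determinant one, to every site of the first track. Let $g=K(u)FK(\zeta)$, so that $\delta(g)\leq C\sqrt{\eps(\Psi)}$ for every realization. We claim that
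\begin{equation}\label{twirl}
\E\big(g_\bt^*(\I-\Lambda_y)g_\bt\big)\leq 1/400 .
\end{equation}

If $\by$ is not generic, then $y^i=\sigma^sy^j$ for some $i,j$ with $t_i=t_j=:t$ and some $s\in\Z_t$ with $(j,s)\neq(i,0)$. Let $\Delta$ be the projector onto this event. It is the product of the $t$ commuting projectors $\Delta_\tau$ onto $\{y^i_\tau=y^j_{\tau+s}\}$.

Fix $\bx$, and suppose that $x^i$ and $x^j$ both have period larger than $t/3$, hence equal to $t$ or $t/2$. On the two sites of $\Delta_\tau$, the operator $K(u)$ acts by the values of $u$ at $\sigma^\tau x^i$ and $\sigma^{\tau+s}x^j$. A given point of $\Omega$ occurs in this way for at most four values of $\tau$. So each $\tau$ shares a point with at most six others, and we can select at least $t/7$ values of $\tau$ no two of which share a point. The selected factors act on disjoint sites and are conjugated by independent matrices.

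On its two sites, $\Delta_\tau$ has rank $q$ and its range consists of symmetric tensors. Its average has norm $2/(q+1)$ if the two matrices coincide, and $1/q$ if they are independent. Both numbers are at most $q^{-1/2}$. Bounding the other factors by $\I$, we obtain
\begin{equation}
\E\big(K(u)_\bt^*\,\Delta\,K(u)_\bt\big)\leq q^{-t/14}+P_i+P_j ,
\end{equation}
where $P_i$ projects onto the event that $x^i$ has period at most $t/3$.

The conjugate of $P_i$ by $F$ acts on the first track of the $i$th ring only. It is positive, and its diagonal entries are at most $2q^{t/3}q^{-t}$. Averaging over conjugation by $K(\zeta)$ preserves these entries and makes the operator block diagonal. Indeed, the phases $\prod_\tau\zeta(\sigma^\tau x)$ attached to the primitive orbits are centered, independent, and independent of the phases of the other words. We take as blocks the primitive orbits and the set of all nonprimitive words. Each block has at most $2q^{t/2}$ elements, so its trace, and hence its norm, is at most $4q^{-t/6}$.

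Thus $\E(g_\bt^*\Delta g_\bt)\leq9q^{-t/14}$. For each $i$ there are at most $nt_i$ events $\Delta$, and $t\,q^{-t/14}\leq112\,q^{-t/15}$ for all $t$. The left side of (\ref{twirl}) is therefore at most $1008\,n^2q^{-t_*/15}$, which proves the claim.

By (\ref{twirl}), $\E\|(\I-\Lambda_y)g_\bt\Psi g_{\bt'}^*\|^2\leq1/400$. Hence $\|(\I-\Lambda_y)\Psi\|\leq1/20+C\sqrt{\eps(\Psi)}$. The same argument applies to the other track, and to multiplication on the right. Adding the four bounds gives the result.
\ep

\begin{prop}\label{kazh}
There is $\eps_0>0$, depending on $q$ only, with the following property. Under Assumption N, the pairings are linearly independent, and $\eps(\Psi)\geq\eps_0$ for every unit vector $\Psi$ orthogonal to all of them.
\end{prop}
\proof
If a pairing exists, Lemma \ref{escape} applied to it shows that $\Lambda'\neq0$. Distinct pairings send a generic configuration to distinct configurations, so they are linearly independent.

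Let $\Psi$ be a unit vector, $\eps=\eps(\Psi)$, and
$$
\Psi_1=\Lambda\,\big(\E\,\pi_{\bt,\bt'}(K(u))\Psi\big)\,\Lambda',\qquad
\Psi_2=\Lambda\,\big(\E\,\pi_{\bt,\bt'}(K'(u))\Psi\big)\,\Lambda' .
$$
By Proposition \ref{rigid}, both are within $C\sqrt\eps$ of $\Lambda\Psi\Lambda'$.

Consider the block $\bra\bx|\Psi|\bx'\ket$, an operator on the second track, for generic $\bx$ and $\bx'$. The action of $K(u)$ multiplies it on the left by the tensor product of the matrices $u(\sigma^\tau x^i)$, and on the right by that of the matrices $u(\sigma^\tau x'^{\,i})^*$. Each value of $u$ occurs at most once on each side. For $a$ with law $\lambda$, we have $\E(a)=0$ and $\E(aha^*)=q^{-1}\tr(h)\,\I$. So the averaged block vanishes unless the same points of $\Omega$ occur on both sides. In that case $\bx=w\bx'$ for a unique pairing $w$, and the averaged block is a multiple of $w$ acting on the second track. The same holds for $K'(u)$ with the tracks exchanged. Consequently,
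\begin{equation}
\Psi_1=\sum_{w,\bx',\by'}c_1(w,\bx')\,|w\bx',w\by'\ket\bra\bx',\by'|,\quad
\Psi_2=\sum_{w,\bx',\by'}c_2(w,\by')\,|w\bx',w\by'\ket\bra\bx',\by'| ,
\end{equation}
where $\bx'$ and $\by'$ run independently over the generic configurations.

The matrix units in these sums are orthonormal. Averaging the coefficients over $\by'$ is an orthogonal projection in their span. It fixes $\Psi_1$, and it maps $\Psi_2$ to $\Lambda\Phi\Lambda'$ for some linear combination $\Phi$ of pairings. Hence $\|\Lambda\Phi\Lambda'\|\leq1$ and $\|\Psi_1-\Lambda\Phi\Lambda'\|\leq\|\Psi_1-\Psi_2\|\leq C\sqrt\eps$.

The vector $\Phi$ is fixed by the layers, so Lemma \ref{escape} gives $\|\Phi-\Lambda\Phi\Lambda'\|\leq\|\Phi\|/5$. In particular $\|\Phi\|\leq5/4$. Applying the lemma to $\Psi$ as well, we find
\begin{equation}
\|\Psi-\Phi\|\leq\frac15+\frac14+C\sqrt\eps .
\end{equation}
If $\Psi$ is orthogonal to the pairings, the left side is at least $1$. This bounds $\eps$ from below.
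\ep

\section{Random framework}\label{rand}

Let $A_0,A_1,\dots$ be independent random elements of $SU(q^2)$, the law of $A_j$ depending on the parity of $j$ only. The random circuit is
\begin{equation}\label{UL}
U_L=B_1(A_{2L-1})B_0(A_{2L-2})\cdots B_1(A_1)B_0(A_0)\ \in\ {\cal U}.
\end{equation}
For any representation $\pi$, independence gives
\begin{equation}\label{power}
\E\,\pi(U_L)=\cM^L,\qquad\mbox{where }\cM=\E\,\pi(U_1),\quad\|\cM\|\leq1 .
\end{equation}

We say that a probability $\mu$ on a compact group is {\it gapped} if there is $\vartheta<1$ such that $\|\int\rho\,d\mu\|\leq\vartheta$ for all nontrivial irreducible representations $\rho$. On $SU(d)$, every probability with a density is gapped, however small its support. By the theorem of Bourgain and Gamburd \cite{BG}, so is every finitely supported probability whose support contains $\I$, has algebraic entries and generates a dense subgroup.

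A gate is {\it entangling} if it is neither of the form $a\otimes b$ nor of the form $(a\otimes b)\,{\rm SWAP}$.

\medskip

{\bf Assumption G:} One of the following holds.\\
a) The laws of $A_0$ and $A_1$ are gapped on $SU(q^2)$.\\
b) For $j=0,1$, $A_j=W_j(a_j\otimes b_j)$. Here $W_j\in SU(q^2)$ is a fixed entangling gate, and $a_j,b_j$ are independent with gapped laws on $SU(q)$.

\medskip

Case a) includes Haar distributed gates. Case b) is needed in Section \ref{dual}. From now on, constants may depend on the laws of the gates.

\subsection{Spectral properties}

\begin{lem}\label{contr}
Under Assumption G, there is $c>0$ with the following property. Let $\pi$ be a representation and $\cV$ a subspace invariant under the layers. If $\eps(\Psi)\geq\eps_1$ for all unit vectors $\Psi\in\cV$, then $\|\cM^2|_\cV\|^2\leq1-c\,\eps_1^2$.
\end{lem}
\proof
Let $O$ be the average of a representation with respect to a gapped law, and let $P$ project onto the invariant vectors. Then
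\begin{equation}\label{loss}
\|O\Psi\|^2\leq\|\Psi\|^2-(1-\vartheta^2)\|\Psi-P\Psi\|^2,\qquad\|O\Psi-\Psi\|\leq2\|\Psi-P\Psi\| .
\end{equation}
Take a unit vector $\Psi\in\cV$ and write $\|\cM^2\Psi\|^2=1-\kappa^2$. It is enough to find a unit vector $\Psi'\in\cV$ with $\eps(\Psi')\leq C\kappa$.

In case a), $\cM=O_1O_0$ with $O_j=\E\,\pi(B_j(A_j))$. By (\ref{loss}), $\Psi$ is within $C\kappa$ of a vector fixed by all the $B_0(A)$. Likewise, $O_0\Psi$ is within $C\kappa$ both of $\Psi$ and of a vector fixed by all the $B_1(A)$. So we can take $\Psi'=\Psi$.

In case b), let $H=SU(q)\otimes SU(q)$, and note that $B_0(H)=B_1(H)$. We have
$$
\cM=\pi(B_1(W_1))\,O_1\,\pi(B_0(W_0))\,O_0,\qquad O_j=\E\,\pi(B_j(a_j\otimes b_j)),
$$
and a product of two gapped laws is gapped. Put $\Psi'=\pi(B_0(W_0))\Psi$. Apply (\ref{loss}) to the first three averages that act in $\cM^2\Psi$. It shows that each of $\Psi$, $\Psi'$ and $\pi(B_1(W_1))\Psi'$ is within $C\kappa$ of a vector fixed by $B_0(H)$. Hence $\Psi'$ is moved by at most $C\kappa$ by the elements of
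$$
B_0(W_0HW_0^{-1}),\qquad B_0(H)=B_1(H),\qquad B_1(W_1^{-1}HW_1).
$$
It remains to see that, for an entangling $W$, every element of $SU(q^2)$ is a product of boundedly many elements of $H$ and $WHW^{-1}$. This fact is due to \cite{BB}, and we recall the argument. The Lie algebra ${\mathfrak h}$ of $H$ is maximal in ${\mathfrak{su}}(q^2)$, because the quotient ${\mathfrak{su}}(q)\otimes{\mathfrak{su}}(q)$ is irreducible. A gate that normalizes ${\mathfrak h}$ permutes its two simple ideals, hence the two tensor factors, and is not entangling. So the connected groups $H$ and $WHW^{-1}$ generate $SU(q^2)$. The number of factors is bounded by Baire's theorem and compactness.
\ep

We can now state the main result on the circuits (\ref{UL}).

\begin{thm}\label{gap}
Under Assumption G, there are $C,\gamma>0$ such that, for all $\bt,\bt'$ satisfying Assumption N and all $L\geq0$,
\begin{equation}
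\big\|\E\,\pi_{\bt,\bt'}(U_L)-\Pi\big\|\leq Ce^{-\gamma L}.
\end{equation}
Here $\Pi$ is the orthogonal projector onto the span of the pairings, and its rank is the number of pairings. The constants depend only on $q$ and on the laws of the gates.
\end{thm}
\proof
The layers fix the range of $\Pi$ pointwise and preserve its orthogonal complement. On this complement, $\|\cM^2\|^2\leq1-c\,\eps_0^2$ by Proposition \ref{kazh} and Lemma \ref{contr}. Now use (\ref{power}).
\ep

\subsection{Designs and complexity}

Here $U_L$ acts on a single ring $\cH_t$. Let $U$ be Haar distributed on the group of all unitaries of $\cH_t$ that commute with $T$.

\begin{cor}
Assume G, and let $n\leq10^{-3}q^{t/30}$ and $0<\eta<1$. If $L\geq C(nt+\log(1/\eta))$, the channels $\varrho\mapsto\E(U_L^{\otimes n}\varrho\,U_L^{*\otimes n})$ and $\varrho\mapsto\E(U^{\otimes n}\varrho\,U^{*\otimes n})$ differ by at most $\eta$ in diamond norm.
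\end{cor}
\proof
Take $\bt=\bt'=(t,\dots,t)$. The second channel is an orthogonal projector. Its range contains the pairings and is fixed by the layers, so it equals $\Pi$. The diamond norm is at most $q^{2nt}$ times the norm in Theorem \ref{gap}.
\ep

The usual counting argument, see \cite{BHH} and \cite{CHHLMT}, gives the following.

\begin{cor}
Assume G and fix a finite set of two-site gates. There is $c>0$ such that the following holds for $t$ large and $t\leq L\leq q^{t/40}$, with probability at least $1-e^{-cL}$. Every product $V$ of at most $cL/\log t$ of these gates, placed on arbitrary pairs of sites, satisfies $|\bra0,0|V^*U_L|0,0\ket|^2<1/2$.
\end{cor}
\proof
Take $n=\lceil L/t\rceil$. The vector $|0,0\ket$ lies in the subspace $\{T=1\}$, whose dimension is at least $q^{2t}/t$. By Markov's inequality and Theorem \ref{gap}, a given $V$ violates the bound with probability at most
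$$
2^n\big((ntq^{-2t})^n+Ce^{-\gamma L}\big)\leq e^{-c'L}.
$$
There are at most $(Ct^2)^r$ products of at most $r$ gates, and a union bound concludes.
\ep

\section{Rings of Fixed Size}\label{fixed}

We now fix $t$ and drop Assumption N. Let $\cH_{t,k}$, $k\in\Z_t$, be the eigenspaces of $T$, and let $d_k$ be their dimensions. Every $T$-orbit of basis vectors of length $t$ contributes one dimension to each of them, so
\begin{equation}\label{dk}
d_k\geq(q^{2t}-2q^t)/t .
\end{equation}
Let $G\subset U(\cH_t)$ be the closed group generated by the layers. Let $\fg$ be its complexified Lie algebra, which is stable under taking adjoints. Since $SU(q^2)$ has no nontrivial character, $G\subset\prod_kSU(\cH_{t,k})$.

By Proposition \ref{rigid}, a vector fixed by $G$ in any representation of $U(\cH_t)$ is fixed by $K(u)$ and $K'(u)$, for all $u:X_t\to SU(q)$. By the Peter-Weyl theorem, these operators belong to $G$. So for every $h:X_t\to\fsl(\C^q)$, the algebra $\fg$ contains
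\begin{equation}
\dot K(h)=\sum_{x}|x\ket\bra x|\otimes\sum_\tau h(\sigma^\tau x)_{y_\tau},
\end{equation}
as well as the operator $\dot K'(h)$ obtained by exchanging the tracks.

Let $t\geq2$. We shall use the following test for primitivity:
\begin{equation}\label{prim}
y\in X_t\mbox{ not primitive}\ \Longrightarrow\ \phi_a(y):=\sum_{\tau\in\Z_t:\,y_\tau=a}e^{2\pi i\tau/t}=0\ \mbox{ for all }a\in\Z_q .
\end{equation}
In particular, if two words differ in exactly one letter, at least one of them is primitive.

Let $x^\circ=(1,0,\dots,0)\in X_t$, and let $\cV$ be the span of the orthonormal vectors $T^\tau|x^\circ,y\ket$. We identify $\cV$ with $l^2(\Z_t)\otimes l^2(X_t)$, so that $T$ shifts the first factor. Operators on a subspace are extended by zero on its orthogonal complement.

\begin{lem}\label{seed}
If $t\geq2$ and $(q,t)\neq(2,2)$, then $\fg\supset\fsl(\cV\cap\cH_{t,k})$ for every $k$.
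\end{lem}
\proof
Fix letters $a\neq b$. For $y$ with $y_0=a$, let $y'$ be the word obtained by replacing $y_0$ with $b$. Then
\begin{equation}\label{sum}
\dot K\big(1_{\{x^\circ\}}\,|b\ket\bra a|\big)=\sum_{y:\,y_0=a}\I\otimes|y'\ket\bra y|\ \in\ \fg .
\end{equation}
We separate the terms by their weights. Let $e_c$ be the projection of the $c$th basis vector of $\R^q$ onto the vectors of zero sum. Define $\ell_y:X_t\to\R^q$ by $\ell_y=\sum_\tau1_{\{\sigma^\tau y\}}\,e_{x^\circ_\tau}$. Let $h$ take real diagonal traceless values, which we view as vectors of zero sum. Then $\dot K'(h)$ multiplies $T^\tau|x^\circ,y\ket$ by $\bra h|\ell_y\ket$. The term $y$ of (\ref{sum}) is thus a joint eigenvector of the maps ${\rm ad}\,\dot K'(h)$, with weight $\ell_{y'}-\ell_y$.

These weights are distinct. Indeed, $\ell_y$ is supported on the orbit of $y$, and its values add up to $e=e_1+(t-1)e_0$. This vector is nonzero because $(q,t)\neq(2,2)$. The orbits of $y$ and $y'$ differ, since their letter counts do. So the weight has total $e$ on the orbit of $y'$ and total $-e$ on the orbit of $y$, and vanishes elsewhere. It therefore determines both orbits, and both functions $\ell_y$ and $\ell_{y'}$. One of the words $y,y'$ is primitive, and it is then the only point at which its function takes the value $e_1$. Hence the weight determines $y$.

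It follows that each term of (\ref{sum}) belongs to $\fg$. Using the translates of $x^\circ$ in (\ref{sum}), we get the same conclusion for a change of letter at any other position. These matrix units generate $\I\otimes\fsl(l^2(X_t))$.

By the same argument with the tracks exchanged, $\fg$ contains
$$
\sum_\tau T^\tau|\sigma^{-1}x^\circ,x^\circ\ket\bra x^\circ,x^\circ|T^{-\tau}=T^{-1}\otimes|\sigma x^\circ\ket\bra x^\circ| .
$$
Since $\fsl(l^2(X_t))$ is simple, commutators give $T^{-1}\otimes\fsl(l^2(X_t))\subset\fg$, and then the same for all powers of $T$. Linear combinations of these powers yield the spectral projectors of $T$.
\ep

\begin{thm}\label{group}
If $(q,t)\neq(2,2)$, then $G=\prod_{k\in\Z_t}SU(\cH_{t,k})$. Under Assumption G, the law of $U_L$ on $\cH_t$ converges to the Haar measure of this group.
\end{thm}
\proof
The first claim is clear for $t=1$, so let $t\geq2$. Choose a subspace $\cV_k$ of maximal dimension such that $\cV\cap\cH_{t,k}\subset\cV_k\subset\cH_{t,k}$ and $\fsl(\cV_k)\subset\fg$. This is possible by Lemma \ref{seed}.

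We first show that $\cV_k$ is invariant under $\fg$. As $\dim\cV_k\geq q^t\geq3$, the space ${\rm Hom}(\cV_k,\cV_k^\perp)$ is a full isotypic component of ${\rm End}(\cH_t)$ under $\fsl(\cV_k)$. If some element of $\fg$ did not preserve $\cV_k$, then $\fg$ would contain ${\rm Hom}(\cV_k,\C\xi)$ for a nonzero $\xi\in\cH_{t,k}$ orthogonal to $\cV_k$. Together with their adjoints, these operators generate $\fsl(\cV_k\oplus\C\xi)$, which contradicts maximality.

The invariant subspace $\oplus_k\cV_k$ contains all the vectors $|x^\circ,y\ket$. If $y$ is primitive, the operators $\dot K'(h)$ change the letters of $x$ one at a time in $|x,y\ket$. So this subspace contains $|x,y\ket$ for all $x$ and all primitive $y$. Its orthogonal complement is invariant too, and consists of vectors supported on nonprimitive $y$.

Let $\xi$ be in this complement and let $y$ be nonprimitive. Put $a=y_0$, choose $b\neq a$, and define $y'$ as before. Since $y'$ is primitive, the coefficient of $\dot K(|b\ket\bra a|)\xi$ at $(x,y')$ vanishes. This coefficient is the sum of $\xi(x,y^{(\tau)})$ over the positions $\tau$ with $y'_\tau=b$, where $y^{(\tau)}$ is $y'$ with that letter replaced by $a$. Now $\phi_a(y^{(\tau)})=e^{2\pi i\tau/t}-1$, so $y^{(\tau)}$ is primitive for $\tau\neq0$ by (\ref{prim}). The sum reduces to $\xi(x,y)$. Hence $\xi=0$ and $\cV_k=\cH_{t,k}$, which proves the first claim.

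In a nontrivial irreducible representation of $G$, the continuous function $\eps$ does not vanish on the unit sphere. The proof of Lemma \ref{contr} involves the layers only, and gives $\E\,\pi(U_L)\to0$. The second claim follows by the Peter-Weyl theorem.
\ep

\subsection{Example}\label{ex}

Let $q=t=2$. The sector $\{T=-1\}$ is $\bigwedge^2(\C^2\otimes\C^2)$. The layer $B_0(A)=A\otimes A$ preserves on it the nondegenerate symmetric bilinear form $(\xi,\xi')\mapsto\xi\wedge\xi'$.

Under $SU(2)\times SU(2)$, this sector is the sum of two inequivalent self-dual irreducible representations of dimension three. They are therefore orthogonal for the form. The exchange of the sites $x_0$ and $x_1$ acts as $+1$ on one of them and as $-1$ on the other, so it preserves the form. It also conjugates the group of layers $B_0$ to the group of layers $B_1$. Hence all of $G$ preserves the form.

The tensor square of the sector thus contains a vector fixed by $G$. The projector onto it is fixed by the layers in $\pi_{\bt,\bt}$, with $\bt=(2,2)$. It is not a combination of pairings, since on this tensor square the pairings span only the identity and the flip. The eight pairings are linearly independent, because $T$ has at least two orbits of length two. Under Assumption G, Lemma \ref{contr} gives
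\begin{equation}
\lim_{L\to\infty}\E\,|\tr U_L|^4\geq9>2!\,t^2 .
\end{equation}

\section{Dual-Unitary Circuits}\label{dual}

The {\it dual} of a gate $V$ is defined by $\bra b,d|\tilde V|a,c\ket=\bra c,d|V|a,b\ket$, and $V$ is {\it dual-unitary} if both $V$ and $\tilde V$ are unitary. We call such a gate {\it interacting} if it is not of the form $(a\otimes b)\,{\rm SWAP}$. In that case $\tilde V$ is entangling. Indeed, duality preserves the gates $(a\otimes b)\,{\rm SWAP}$, and if $\tilde V$ were a product then $V$ would have rank one.

Fix two interacting dual-unitary gates $V_0,V_1$. We multiply them by phases so that $\det\tilde V_j=1$, which only rotates the spectrum of the operator below. On $2L$ spins labeled by $\Z_{2L}$, the Floquet operator is
\begin{equation}
\U_L=\prod_{j\ {\rm odd}}(G_j)_{j,j+1}\prod_{j\ {\rm even}}(G_j)_{j,j+1},\qquad
G_j=(v_j\otimes v'_j)\,V_{j\ {\rm mod}\ 2}.
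\end{equation}
The matrices $v_j,v'_j\in SU(q)$ are all independent, and their laws are gapped and depend only on the parity of $j$. This is the model of \cite{BKP2}, with no restriction on $q$ or on the interacting gates.

\begin{lem}\label{duality}
Let $A_j=\tilde V_{j\ {\rm mod}\ 2}\,(v'_{j-1}\otimes v_j^T)$ for $j\in\Z_{2L}$. These gates are independent and satisfy Assumption G b). For all $t\geq1$ simultaneously,
\begin{equation}
\tr\U_L^t=\tr_{\cH_t}U_L .
\end{equation}
\end{lem}
\proof
Write the left side as a sum over the states $s_{j,m}$ of spin $j$ after $m$ half steps, $m\in\Z_{2t}$. Regard the history of spin $j$ as a basis vector of $\cH_t$, with $x_\tau=s_{j,2\tau}$ and $y_\tau=s_{j,2\tau+1}$. The $t$ factors containing $G_j$ form the matrix element of $B_{j\ {\rm mod}\ 2}(\tilde G_j)$ from the history of spin $j$ to that of spin $j+1$. So the sum equals $\tr\big(B_1(\tilde G_{2L-1})\cdots B_0(\tilde G_0)\big)$.

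Now $\tilde G_j=(\I\otimes v'_j)\tilde V_{j\ {\rm mod}\ 2}(\I\otimes v_j^T)$. Since $B_0(\I\otimes v)=B_1(v\otimes\I)$ and $B_1(\I\otimes v)=B_0(v\otimes\I)$, each $v_j'$ can be moved into the next layer, cyclically under the trace. Finally, transposition preserves gapped laws.
\ep

Let $Z_1,Z_2,\dots$ be independent centered circular complex Gaussians with $\E|Z_s|^2=s$.

\begin{thm}\label{sff}
i) There are $C,\gamma>0$ such that, for all $L$ and all $\bt,\bt'$ satisfying Assumption N,
\begin{equation}\label{mom}
\Big|\,\E\Big(\prod_{i=1}^n\tr\U_L^{t_i}\prod_{i=1}^{n'}\overline{\tr\U_L^{t'_i}}\Big)-\E\Big(\prod_{i=1}^nZ_{t_i}\prod_{i=1}^{n'}\overline{Z_{t'_i}}\Big)\Big|\leq C\,q^{2(|\bt|+|\bt'|)}e^{-\gamma L}.
\end{equation}
ii) Fix $r$, and let $t_1<\dots<t_r$ depend on $L$, with $t_1\to\infty$ and $t_r/L\to0$. Then $(t_i^{-1/2}\tr\U_L^{t_i})_{i\leq r}$ converges, in law and with all moments, to a vector of independent standard complex Gaussians.

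\noindent iii) Fix $t$ with $(q,t)\neq(2,2)$. Then $\tr\U_L^t$ converges in law to $\sum_{k\in\Z_t}\tr g_k$, where the $g_k$ are independent and Haar distributed on $SU(d_k)$. In particular,
\begin{equation}\label{nt}
\lim_{L\to\infty}\E\,|\tr\U_L^t|^{2n}=n!\,t^n\qquad\mbox{for all }n<\min_kd_k .
\end{equation}
For $q=t=2$, formula (\ref{nt}) fails at $n=2$.
\end{thm}
\proof
By Lemma \ref{duality}, the first expectation in (\ref{mom}) is the trace of $\E\,\pi_{\bt,\bt'}(U_L)$, which acts on a space of dimension $q^{2(|\bt|+|\bt'|)}$. The second one is the number of pairings, that is $\tr\Pi$. So i) follows from Theorem \ref{gap}.

In the regime of ii), a moment of fixed order satisfies Assumption N for large $L$, and the right side of (\ref{mom}) tends to zero. The method of moments gives ii).

The convergence in iii) follows from Theorem \ref{group}. The moments converge because the traces are bounded by $q^{2t}$. For $g$ Haar distributed on $SU(d)$ and $a,b<d$, invariance under the center and Schur-Weyl duality give
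$$
\E\big((\tr g)^a(\overline{\tr g})^b\big)=\delta_{ab}\,a! .
$$
So for $n<\min_kd_k$ the variables $\tr g_k$ can be replaced by independent standard complex Gaussians, which yields (\ref{nt}). The last statement is the example of Section \ref{ex}.
\ep

Together with (\ref{dk}), this proves (\ref{conj}). We also obtain the Gaussian fluctuations of the circular unitary ensemble for linear statistics of the eigenphases on a mesoscopic scale $1/m$.

\begin{cor}
Let $\varphi$ be continuous with compact support in $[0,\infty)$. If $m\to\infty$ and $m/L\to0$, then $m^{-1}\sum_{t\geq1}\varphi(t/m)\tr\U_L^t$ converges in law to a centered circular complex Gaussian of variance $\int_0^\infty s|\varphi(s)|^2ds$.
\end{cor}
\proof
Fix $N$, and choose $t_0$ with $N\leq10^{-3}q^{t_0/30}$. The terms with $t<t_0$ contribute $O(1/m)$ for every realization. By (\ref{mom}), the moments of total order at most $N$ of the remaining sum differ from those of $m^{-1}\sum_{t\geq t_0}\varphi(t/m)Z_t$ by $O(e^{Cm-\gamma L})$, where $C$ depends on $N$ and $\varphi$. The variance of this Gaussian is a Riemann sum for the integral.
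\ep

\begin{rem}
The results have three limitations. Beyond the range of Assumption N we prove convergence on each ring, but no uniform rate. The bound (\ref{mom}) gives no information for $t\gg L$, and so none on the scale of the level spacing. Finally, our assumptions on the disorder exclude circuits with time reversal symmetry, such as the kicked Ising chain.
\end{rem}

\end{document}
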